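# Beating Yen's Bound for $k$ Shortest Simple Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Listing the $k$ shortest $s$–$t$ paths of a weighted digraph with $n$ vertices and $m$ edges is a classical problem. If vertices may repeat, it takes $O(m+n\log n+k)$ time [Eppstein, SICOMP 1998]. If the paths must be simple, the standard bound is $\tilde O(kmn)$ [Yen, Management Science 1971], and the best known algorithms still pay for one All-Pairs Shortest Paths computation per path.

We show that this is unnecessary. For integer weights, we give a deterministic combinatorial algorithm with running time $\tilde O(mn+kn\sqrt m)$. Thus $\sqrt m$ paths can be listed in essentially the time that Yen's algorithm needs for two. On dense graphs the bound is $\tilde O(n^3+kn^2)$, and we prove that this is optimal among combinatorial algorithms unless 7-cliques can be detected combinatorially in time $O(n^{7-\varepsilon})$. The lower bound applies even to approximating the weight of the $k$-th path within a factor below 2. Both results treat the $k$ paths as rounds of a dynamic problem in which little changes between rounds; our hardness proof takes this idea from the lower bounds of Hu, Nogler, and Saha for dynamic Tree Edit Distance.

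## 1 Introduction

The $k$ Shortest Simple Paths Problem ($k$-SSP) asks for the $k$ lightest $s$–$t$ paths that repeat no vertex. It dates back to 1963 [CKR63]. Ranked lists of paths are used in network routing, transportation planning, and the reconstruction of biological pathways; see the survey [Epp14].

For weighted digraphs, the algorithms of Yen [Yen71] and Lawler [Law72] run Dijkstra's algorithm up to $n$ times per path, for a total of $O(kn(m+n\log n))$ time. Gotthilf and Lewenstein [GL09] reduced the problem to $O(k)$ instances of All-Pairs Shortest Paths (APSP) and obtained $O(kn(m+n\log\log n))$. With the recent subcubic APSP algorithm of Alman and Vassilevska Williams [AV26], their reduction gives $O(kn^{2.9995})$ for polynomially bounded integer weights. Other algorithms are faster in practice but have Yen's worst case [HMS07, KM16].

One APSP computation is hard to avoid, since the case $k=2$ is already subcubically equivalent to APSP [VW18]. This does not explain why the cost should be paid $k$ times.

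<p align="center"><i>Question 1: Can k-SSP be solved polynomially faster than by k APSP computations?</i></p>

**Special Cases and Approximation.** Better bounds are known for several variants. Undirected graphs admit $O(k(m+n\log n))$ time [KIM82], and unweighted digraphs admit $\tilde O(km\sqrt n)$ time [RZ12]. For small integer weights, fast matrix multiplication helps [Vas11]. After a $3/2$-approximation by Roditty [Rod10], Bernstein [Ber10] gave a $(1+\varepsilon)$-approximation in $\tilde O(km/\varepsilon)$ time.

All of these spend at least linear time on each path. When vertices may repeat, Eppstein's algorithm [Epp98] needs only constant time per implicitly represented path after preprocessing.

<p align="center"><i>Question 2: After polynomial preprocessing, can simple paths be listed in truly sublinear time each, at least approximately?</i></p>

### Our Results.

We answer the first question positively. We answer the second negatively for combinatorial algorithms, under a clique conjecture.

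> **$k$ Shortest Simple Paths**
> **Input:** A digraph $G=(V,E)$ with weights $w:E\to\{0,\dots,W\}$, vertices $s\ne t$, and an integer $k$.
> **Output:** The $k$ lightest simple $s$–$t$ paths, with ties broken arbitrarily, or all such paths if there are fewer than $k$.

Throughout, $\tilde O(\cdot)$ hides factors polylogarithmic in $n$ and $W$.

**Main Theorem 1.** *A deterministic combinatorial algorithm solves $k$-SSP in time $\tilde O(mn+kn\sqrt m)$.*

This improves on $\tilde O(kmn)$ by a factor of $\min(k,\sqrt m)$ at every density. For $k\ge\sqrt n$, it also matches or improves the bound of [RZ12] for unweighted graphs. The algorithm can use any faster APSP routine as well.

**Main Theorem 2.** *Suppose that APSP with polynomially bounded integer weights can be solved in time $O(n^\alpha)$, where $2<\alpha\le3$. Then $k$-SSP with such weights can be solved in time $\tilde O(n^\alpha+kn^{\alpha-1}+km)$. In particular, by [AV26], it can be solved in time $\tilde O(n^{2.9995}+kn^2)$.*

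Our lower bound uses the following conjecture, which is also used in [HNS25]. As usual, "combinatorial" is an informal term that excludes fast matrix multiplication and related algebraic methods.

**Conjecture 1.1 (Combinatorial $q$-Clique).** *For every $\varepsilon>0$, no combinatorial algorithm detects a $q$-clique in an $N$-vertex graph in time $O(N^{q-\varepsilon})$.*

Several fine-grained hypotheses have recently been refuted [AV26, Fis26], so we record which $q$ each conclusion needs. The reduction itself (Theorem 6.4) is unconditional.

**Main Theorem 3.** *Let $c,\varepsilon>0$. Suppose that a combinatorial algorithm approximates the weight of the $k$-th shortest simple path within a factor smaller than 2, for weights in $\{0,1,2\}$, in time $\tilde O(n^c+kn^{2-\varepsilon})$. Then Conjecture 1.1 fails for some $q$. One can take $q=3$ if $c<3$, and $q=7$ if $c=3$.*

Together with the hardness of $k=2$ [VW18], this shows that neither term of $\tilde O(n^3+kn^2)$ can be improved polynomially by a combinatorial algorithm, assuming Conjecture 1.1. Since $m\le n^2$, it also shows that the near-linear time per path in Bernstein's approximation is conditionally optimal.

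Two gaps remain. On sparse graphs, the cost per path lies between $m$ and $n\sqrt m$. Also, our running time depends on $\log W$, whereas Yen's algorithm handles real weights.

## 2 Overview

**Rounds with a Small Varying Part.** Hu, Nogler, and Saha [HNS25] prove lower bounds for dynamic Tree Edit Distance as follows. They fix part of a clique and let an instance of a cubic-time problem search for the rest. They arrange that the fixed part touches very little of the instance, so running through all its choices is a short sequence of updates. (Earlier reductions from static to dynamic problems include [AV14, JX22].)

We use this scheme for our lower bound. Our algorithm resembles it in that it rewrites the cubic-time subproblems of $k$-SSP as rounds that differ in one vertex, and then solves the rounds together. Our lower bound makes a single static graph run through the rounds by itself.

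**Algorithm for $k$-SSP.** Yen's algorithm fixes a prefix of a known path, deletes its vertices, and looks for deviations from the rest of that path. Two such subproblems may differ in $\Omega(n)$ vertices. We show that, after a cheap check, it suffices to delete the prefix vertices at which known paths *branch*. The trie of $k$ paths has fewer than $k$ branching nodes, so a traversal of it visits all subproblems with $O(k)$ updates.

If the updates are known in advance, divide and conquer over rounds and failed edges handles $\sqrt m$ rounds in $\tilde O(mn)$ time. Shrinking a graph to the part touched by an interval of updates is a standard offline technique [Epp94]. Dynamic algorithms have also been used before to rank spanning trees [Fre85].

The difficulty is that each new path creates new subproblems, so the updates are not known in advance. We fix a weight threshold $L$ and call $L-w(R)$ the slack of a path $R$. An approximate test finds, in near-linear time, the deviations that use at most half of the slack. Every remaining deviation halves the slack, so polylogarithmically many offline batches suffice.

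**Lower Bound for $k$-SSP.** A round fixes $r$ vertices and asks for a triangle in their common neighborhood. We let the beginning and the end of a path choose the round. By occupying vertices, they disable the edges that should be absent in that round. The gadget that does this is modeled on the switch of Fortune, Hopcroft, and Wyllie [FHW80].

Each edge that depends on the round creates a constant number of unwanted paths per round. Thus $k$ plays the role of the number of updates in [HNS25], and it stays small because few edges depend on the round.

**Organization of the Paper.** Section 3 fixes notation. Section 4 gives the offline algorithm, which Section 5 uses to prove Main Theorems 1 and 2. Section 6 proves Main Theorem 3.

## 3 Preliminaries

**Graphs.** We write $[i..j]=\{i,\dots,j\}$. The input graph has no loops or parallel edges. After discarding vertices unreachable from $s$, we have $n-1\le m\le n^2$.

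A *walk* may repeat vertices, and a *path* may not. Since weights are nonnegative, every walk contains a path with the same endpoints and no larger weight. We write $P\circ P'$ for concatenation and $G-S$ for $G$ without the vertices or edges in $S$.

For a vertex set $S$, let $\mathrm{dist}_G^S(a,b)$ be the least weight of an $a$–$b$ walk with no *inner* vertex in $S$. We omit $S$ when it is empty. A *Dijkstra call* is a constant number of runs of Dijkstra's algorithm plus $O(m)$ further work, and it takes $\tilde O(m)$ time.

**Thresholds.** Given an integer $L$, we call an $s$–$t$ path *short* if its weight is at most $L$.

> **Threshold Listing**
> **Input:** An instance of $k$-SSP and an integer $L\le nW$.
> **Output:** Any $k$ short paths, or all short paths if there are fewer than $k$.

The following reduction is standard; see [CW05].

**Lemma 3.1.** *$k$-SSP reduces to $O(\log(nW+2))$ calls to Threshold Listing.*

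*Proof.* If the call with $L=nW$ returns fewer than $k$ paths, these are all the paths. Otherwise, binary search finds the least $L$ for which $k$ paths are returned. We output all paths returned for $L-1$. We complete them to $k$ paths with paths of weight exactly $L$ from the call for $L$, which contains enough of them. ∎

## 4 Offline Replacement Distances

This section solves the dynamic problem to which we later reduce $k$-SSP.

> **Offline Replacement Distances**
> **Input:** A weighted digraph $G$, a target $t$, and $K$ rounds. Round $x$ has a set $B_x\subseteq V\setminus\{t\}$, a source $u_x\notin B_x$, and a set $F_x$ of edges with distinct tails. Here $B_0=\emptyset$, and $B_x$ is obtained from $B_{x-1}$ by adding or removing at most one vertex.
> **Output:** $\mathrm{dist}_{G-B_x-e}(u_x,t)$ for every round $x$ and every $e\in F_x$.

**Theorem 4.1.** *Offline Replacement Distances has a deterministic combinatorial algorithm with running time $\tilde O(mn+Kn\sqrt m)$. Under the assumptions of Main Theorem 2, it can be solved in time $\tilde O(n^\alpha+Kn^{\alpha-1})$.*

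*Proof.* We first turn edge failures into vertex failures. Name the vertices by distinct strings of $\beta=\lceil\log_2n\rceil$ bits. The graph $\hat G$ contains $V$ and, for each $v\in V$, the *ports* $(v,i,b)$ with $i\in[1..\beta]$ and $b\in\{0,1\}$. Its edges are the following.

- Each $v\in V$ has an edge of weight 0 to each of its ports.
- For each $(v,v')\in E$ and each $i$, there is an edge of weight $w(v,v')$ from $(v,i,\mathrm{bit}_i(v'))$ to $v'$.

For $e=(v,v')$, let $\Phi(e)=\{(v,i,\mathrm{bit}_i(v')):i\in[1..\beta]\}$. Deleting $\Phi(e)$ destroys every copy of $e$. Any other edge leaving $v$ keeps a copy, because its head differs from $v'$ in some bit. Hence

$$\mathrm{dist}_{G-B_x-e}(u_x,t)=\mathrm{dist}_{\hat G}^{B_x\cup\Phi(e)}(u_x,t).\tag{1}$$

A *block* $(I,X)$ consists of a nonempty interval $I$ of rounds and a set $X\subseteq V$. Let $B_I=\bigcap_{x\in I}B_x$. The set $T$ of *terminals* of the block consists of

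- $t$ and the sources $u_x$ for $x\in I$,
- the vertices that lie in $B_x$ for some but not all $x\in I$, and
- the ports of the vertices in $X$.

Thus $T\cap B_I=\emptyset$ and $|T|\le1+2|I|+2\beta|X|$. The *sketch* of the block is the complete digraph $M$ on $T$ in which $(a,b)$ has weight $\mathrm{dist}_{\hat G}^{T\cup B_I}(a,b)$, possibly $\infty$.

**Claim 4.2.** *For $S\subseteq T$ and $a,b\in T$, we have $\mathrm{dist}_M^S(a,b)=\mathrm{dist}_{\hat G}^{S\cup B_I}(a,b)$.*

*Proof.* Take a walk counted on the right and cut it at its visits to terminals. The pieces have no inner vertex in $T\cup B_I$, so they give a walk in $M$ of no larger weight with no inner vertex in $S$. Conversely, expand each edge of a walk counted on the left into the walk that defines its weight. The result has the same weight and no inner vertex in $S\cup B_I$. ◁

**Claim 4.3.** *Let $I'\subseteq I$ and $X'\subseteq X$. The sketch of $(I',X')$ can be computed from $M$ by one APSP computation on at most $2|T|$ vertices.*

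*Proof.* The terminal set $T'$ of $(I',X')$ is contained in $T$. Moreover, $B_I\subseteq B_{I'}$ and $B_{I'}\setminus B_I\subseteq T$. Put $S=T'\cup(B_{I'}\setminus B_I)$. By Claim 4.2, the required weights are $\mathrm{dist}_M^S(a,b)$ for $a,b\in T'$. To compute them, split each vertex of $S$ into a copy with its outgoing edges and a copy with its incoming edges, and run APSP. ◁

Fix a power of two $y\le n$. Partition the rounds into $\lceil K/y\rceil$ intervals and $V$ into $\lceil n/y\rceil$ groups, each of size at most $y$. For every pair of an interval and a group, compute the sketch directly in $\hat G$. Then halve both $I$ and $X$, obtain the at most four smaller sketches by Claim 4.3, and recurse. The sets $T'$ and $S$ can be read off the updates inside $I$.

The recursion ends at the blocks $(\{x\},\{v\})$. At most one $e\in F_x$ has tail $v$. By (1) and Claim 4.2, its answer is $\mathrm{dist}_M^{\Phi(e)}(u_x,t)$, which takes $\tilde O(1)$ time to compute.

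For the first bound, take $y=\Theta(\sqrt m)$. An initial sketch needs $\tilde O(y)$ runs of Dijkstra's algorithm in $\hat G$, or $\tilde O(ym)$ time. With the Floyd–Warshall algorithm, the recursion below it takes $\sum_j4^j\cdot\tilde O((y/2^j)^3)=\tilde O(y^3)$ time. The total is

$$\tilde O\big((1+K/y)\cdot(n/y)\cdot(ym+y^3)\big)=\tilde O(mn+Kn\sqrt m).$$

For the second bound, take $y=\Theta(n)$. There are $O(1+K/n)$ initial sketches, each obtained by one APSP computation on $\tilde O(n)$ vertices. Below each of them, the level with blocks of size $z$ has $O((n/z)^2)$ blocks.

- If $z\ge n^{\alpha-2}$, the weights are polynomial in $z$, and the assumed algorithm handles the level in time $\tilde O((n/z)^2z^\alpha)$.
- Otherwise, Floyd–Warshall handles it in time $\tilde O((n/z)^2z^3)$.

Both quantities are $\tilde O(n^\alpha)$. ∎

## 5 Algorithms for $k$ Shortest Simple Paths

We now solve Threshold Listing for a fixed $L$. The short paths discovered so far are stored in a trie, and the algorithm stops as soon as there are $k$ of them.

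We identify a node of the trie with its path $Q$ from $s$, and write $\mathrm{last}(Q)$ for the final vertex of $Q$. A node is *inner* if $\mathrm{last}(Q)\ne t$, and *branching* if it has at least two children.

**Definition 5.1.** The *class* $\mathcal C(Q)$ of an inner node $Q$ is the set of $s$–$t$ paths whose longest prefix in the trie is $Q$. The node is *open* if its class contains a short path.

The classes partition the undiscovered paths, as in [Yen71, Law72]. The class of a node can only shrink as the trie grows.

Every inner node is *pending* when it is created. It is later marked *closed*, and this happens only when it is not open. The trie starts with a shortest $s$–$t$ path and grows only through the following operation.

> **Close$(Q)$.** While a lightest path of $\mathcal C(Q)$ exists and is short, insert it. Then mark $Q$ closed.

Each iteration is one Dijkstra call from $\mathrm{last}(Q)$, after deleting the other vertices of $Q$ and the edges that lead to children of $Q$. The operation changes the class of no other existing node.

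Let $R(Q)$ be the path whose insertion created $Q$, and let $\mathrm{slack}(Q)=L-w(R(Q))$. Two invariants hold between operations.

- **(I1)** $R(Q)$ is a lightest $s$–$t$ path with prefix $Q$. This is clear for the first path. A later path was lightest in a class that contained all paths with prefix $Q$.
- **(I2)** A pending node has exactly one child, and both were created by the same insertion. Further children are added only when the node is being closed.

**Definition 5.2.** A *segment* is a maximal sequence $\sigma=(Q_0,\dots,Q_{h-1})$ of pending nodes, each the parent of the next. Write $v_i=\mathrm{last}(Q_i)$, and let $e_i$ be the edge that extends $Q_i$ to its child. Let $G_\sigma$ be $G$ without the vertices of $Q_0$ other than $v_0$. An index $i\in[0..h-1]$ is a *witness* of $\sigma$ if

$$w(Q_0)+\mathrm{dist}_{G_\sigma-e_i}(v_0,t)\le L.$$

By (I2), the segments partition the pending nodes, and all nodes of a segment have the same path $R(\sigma)$ and the same slack. We write $\mathcal C(\sigma)=\bigcup_i\mathcal C(Q_i)$.

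**Lemma 5.3.** *The set $\mathcal C(\sigma)$ consists of the paths $Q_0\circ Z$, where $Z$ is a $v_0$–$t$ path in $G_\sigma$ that misses some $e_i$. Hence $\sigma$ has an open node if and only if it has a witness. Given a witness, one Dijkstra call finds an open node of $\sigma$.*

*Proof.* The $s$–$t$ paths with prefix $Q_0$ are exactly the paths $Q_0\circ Z$ with $Z$ a $v_0$–$t$ path in $G_\sigma$. If $Z$ begins with $e_0,\dots,e_{h-1}$, then $Q_0\circ Z$ extends the child of $Q_{h-1}$ and is not in $\mathcal C(\sigma)$.

Otherwise, for some $i$, the path $Z$ follows $e_0,\dots,e_{i-1}$ and leaves $v_i$ by an edge other than $e_i$. Then $Q_0\circ Z\in\mathcal C(Q_i)$, and $Z$ misses $e_i$ because it visits $v_i$ only once.

Given a witness $i$, compute a shortest $v_0$–$t$ path $Z$ in $G_\sigma-e_i$ and return the node at which $Q_0\circ Z$ leaves the trie. ∎

Our first test finds deviations that use little of the slack. It is a threshold form of the approximation algorithms of [Rod10, Ber10], applied to the reduced weights used in [Epp98]. We give a direct proof.

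**Lemma 5.4 (Screening).** *Let $\sigma$ have slack $\Delta$. With $O(\log n)$ Dijkstra calls, we can either find a witness of $\sigma$ or certify that every path in $\mathcal C(\sigma)$ has weight greater than $L-\Delta/2$.*

*Proof.* Discard the vertices of $G_\sigma$ that cannot reach $t$, and let $d(v)=\mathrm{dist}_{G_\sigma}(v,t)$. Give each edge $(u,v)$ the *cost* $w(u,v)+d(v)-d(u)\ge0$.

By (I1), the suffix $P$ of $R(\sigma)$ from $v_0$ is a shortest $v_0$–$t$ path in $G_\sigma$, so its edges have cost 0. Every $v_0$–$t$ walk $Z$ in $G_\sigma$ satisfies

$$w(Q_0)+w(Z)=L-\Delta+\mathrm{cost}(Z).\tag{2}$$

Set $z_i=v_i$ for $i<h$ and $z_h=t$. Let $G'=G_\sigma-\{e_0,\dots,e_{h-1}\}$. A *jump* is a path in $G'$ from some $z_i$ to some $z_j$ with $i<j$.

If a jump from $z_i$ to $z_j$ has cost at most $\Delta$, then $i$ is a witness. To see this, follow $P$ to $z_i$, take the jump, and follow $P$ from $z_j$. This walk avoids $e_i$, and (2) applies.

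Conversely, if $Q_0\circ Z\in\mathcal C(Q_i)$, then $Z$ contains a jump, namely its part from $z_i$ to the next vertex of $\{z_0,\dots,z_h\}$ on it. That vertex has index larger than $i$, because $Z$ has already visited $z_0,\dots,z_i$.

Call a jump *cheap* if its cost is at most $\Delta/2$. By (2), it suffices to find a jump of cost at most $\Delta$ or to certify that no cheap jump exists.

We recurse on pairs $(J,A)$, where $J\subseteq[0..h]$ is an interval and the vertex set $A$ contains every cheap jump with both indices in $J$. Initially $J=[0..h]$ and $A=V(G')$. If $|J|=1$, there is nothing to do. Otherwise, split $J$ into a lower half $J_1$ and an upper half $J_2$. For each $v\in A$, compute the least cost $d'(v)$ of reaching $v$ in $G'[A]$ from $\{z_i:i\in J_1\}\cap A$.

If $d'(z_j)\le\Delta$ for some $j\in J_2$ with $z_j\in A$, we have found the desired jump. Otherwise, no cheap jump goes from $J_1$ to $J_2$. We then recurse on $(J_1,A_1)$ and $(J_2,A\setminus A_1)$, where

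$$A_1=\{v\in A:d'(v)\le\Delta/2\}.$$

Both calls satisfy the invariant. A cheap jump within $J_1$ lies in $A_1$ by definition. A cheap jump within $J_2$ avoids $A_1$, since otherwise its endpoint $z_j$ would have $d'(z_j)\le\Delta/2+\Delta/2$.

The sets $A$ at one depth are disjoint, so each of the $O(\log n)$ depths costs one Dijkstra call in total. ∎

The graphs $G_\sigma$ of different segments are too far apart for Theorem 4.1. Our second test lets us replace them by graphs that differ little.

**Definition 5.5.** Let $B_\sigma$ be the set of last vertices of the branching proper ancestors of $Q_0$. The segment $\sigma$ is *sealed* if every non-branching proper ancestor $Q$ of $Q_0$ satisfies

$$w(Q)+\mathrm{dist}_{G-B_\sigma-v_0}(\mathrm{last}(Q),t)>L.\tag{3}$$

Distinct ancestors have distinct last vertices, so a proper ancestor is branching exactly when its last vertex lies in $B_\sigma$. The set $B_\sigma$ only grows, so a sealed segment stays sealed.

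**Lemma 5.6 (Sealing).**

1. *One Dijkstra call either confirms that $\sigma$ is sealed or finds an open node.*
2. *If $\sigma$ is sealed, then $i$ is a witness if and only if $w(Q_0)+\mathrm{dist}_{G-B_\sigma-e_i}(v_0,t)\le L$.*

*Proof.* For the first part, compute all distances to $t$ in $G-B_\sigma-v_0$. Suppose that (3) fails, and let $Q$ be the violating ancestor closest to the root. Let $Z$ be a shortest path from $\mathrm{last}(Q)$ to $t$ in this graph.

If $Z$ contained $\mathrm{last}(Q')$ for a proper ancestor $Q'$ of $Q$, then $Q'$ would be non-branching and would also violate (3). Hence $Q\circ Z$ is a path, and it is short.

Let $Q^*$ be the longest common prefix of $Q\circ Z$ and $Q_0$. Since $Q\circ Z$ avoids $v_0$, the node $Q^*$ is a proper ancestor of $Q_0$. Its last vertex lies on $Z$, so it is non-branching. Its only child is therefore a prefix of $Q_0$ and not a prefix of $Q\circ Z$. Thus $Q\circ Z\in\mathcal C(Q^*)$, and $Q^*$ is open.

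For the second part, $G_\sigma$ is a subgraph of $G-B_\sigma$, so every witness satisfies the inequality. Conversely, let $Z$ be a $v_0$–$t$ path in $G-B_\sigma-e_i$ with $w(Q_0)+w(Z)\le L$. Suppose that $Z$ contains $\mathrm{last}(Q)$ for a proper ancestor $Q$ of $Q_0$. Then $Q$ is non-branching, and the suffix of $Z$ from $\mathrm{last}(Q)$ avoids $B_\sigma$ and $v_0$. Since $w(Q)\le w(Q_0)$, this contradicts (3). So $Z$ lies in $G_\sigma-e_i$, and $i$ is a witness. ∎

We can now state the algorithm.

> **Algorithm 1 (Threshold Listing).** Compute a shortest $s$–$t$ path. If there is none, or it is not short, return the empty list. Otherwise insert it. While pending nodes exist, run the following *phase*.
>
> **A.** While some segment has not been certified by Lemma 5.4, apply that lemma to it. If it returns a witness, find an open node of the segment and Close it.
>
> **B.** Call the currently pending nodes *old*. While old pending nodes exist, run the following *step*.
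>
> 1. While some old segment is not known to be sealed, apply Lemma 5.6(1) to it. If this returns an open node, Close that node.
> 2. Determine the witnesses of all old segments by one call to Theorem 4.1.
> 3. Process each old segment $(Q_0,\dots,Q_{h-1})$ from item 2. If it has no witness, mark all its nodes closed. Otherwise, find an open node of it and Close that node. Then Close $Q_{\lfloor h/2\rfloor}$ if it is still pending.

The nodes of a segment are created together, so either all of them are old or none is. The witnesses found in B2 remain valid throughout B3, because processing one segment does not affect the classes of another.

**Theorem 5.7.** *Algorithm 1 solves Threshold Listing. It makes $O(k\log n)$ Dijkstra calls and $O(\log n\cdot\log(L+2))$ calls to Theorem 4.1, each with $K=O(k)$. Its remaining work takes $\tilde O(kn)$ time.*

*Proof.* By Lemma 5.3 and the definition of Close, a closed node is never open. So once no node is pending, every short path has been discovered. It remains to bound the work.

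**Claim 5.8.** *Over the whole run, there are $O(k)$ segments and $O(k\log n)$ Dijkstra calls.*

*Proof.* A Close on an open node inserts a path, so there are at most $k$ such operations. Every other Close acts on a midpoint in B3 and directly follows one of these. Hence there are at most $2k$ Close operations, and together they make $O(k)$ Dijkstra calls.

A Close replaces one segment by at most two, and an insertion creates at most one more. Segments never merge, since new nodes are attached below a node that is being closed. So at most $5k$ segments ever exist.

Each screening either certifies its segment or destroys it. Each sealing test either confirms its segment or leads to a new path. Each Dijkstra call from Lemma 5.3 leads to a new path. All three therefore happen $O(k)$ times. ◁

**Claim 5.9.** *Item B2 is an instance of Offline Replacement Distances with $K=O(k)$.*

*Proof.* Traverse the trie depth-first while maintaining a vertex set $B$. At a branching node $Q$, add $\mathrm{last}(Q)$ before visiting the first child and remove it after finishing the last child. Make each change a round with source $t$ and no failed edges. There are fewer than $k$ branching nodes, so this gives fewer than $2k$ rounds.

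When the traversal first reaches the top node of an old segment $\sigma$, we have $B=B_\sigma$. Add a round with source $v_0$ and failed edges $e_0,\dots,e_{h-1}$. These edges have distinct tails, and neither $v_0$ nor $t$ lies in $B_\sigma$. All old segments are sealed after B1, so by Lemma 5.6(2) the answers identify their witnesses. ◁

**Claim 5.10.** *Each phase has $O(\log n)$ steps, and there are $O(\log(L+2))$ phases.*

*Proof.* In B3, every old segment either disappears or loses its midpoint. The maximum length of an old segment therefore at least halves in each step.

Let $\Delta$ be the maximum slack of a pending node at the start of a phase. Every undiscovered short path lies in the class of a pending node, so by (I1) its weight is at least $L-\Delta$. Hence the nodes created in part A also have slack at most $\Delta$.

When part A ends, all segments are certified. By Lemma 5.4, every undiscovered short path now has weight greater than $L-\Delta/2$. The nodes that are pending at the end of the phase were created in part B by such paths, so their slack is less than $\Delta/2$. Slacks are integers in $[0..L]$, which gives the bound. In particular, a phase with $\Delta=0$ is the last. ◁

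The trie has $O(kn)$ nodes, so the bookkeeping takes $O(kn)$ time per step. ∎

The two upper bounds follow.

**Main Theorems 1 and 2 (restated).** *$k$-SSP has a deterministic combinatorial algorithm with running time $\tilde O(mn+kn\sqrt m)$. For polynomially bounded weights, an $O(n^\alpha)$-time APSP algorithm with $2<\alpha\le3$ gives running time $\tilde O(n^\alpha+kn^{\alpha-1}+km)$.*

*Proof.* By Lemma 3.1 and Theorem 5.7, we need $\tilde O(km)$ time plus $\tilde O(1)$ calls to Theorem 4.1 with $K=O(k)$. Substitute the two bounds of that theorem. For the first bound, use $m\le n\sqrt m$. ∎

## 6 Lower Bounds for $k$ Shortest Simple Paths

We first show that the paths of one static graph can run through many rounds.

**Definition 6.1.** A *guarded graph* is a weighted digraph $\Gamma$ with a source $f$, a sink $g\ne f$, and Boolean variables $\xi_1,\dots,\xi_\rho$. Some of its weight-0 edges carry a *guard* of the form $\xi_i=0$ or $\xi_i=1$. For an assignment $\xi$, the graph $\Gamma_\xi$ is obtained by deleting the edges whose guards are false. Let $h_i$ be the number of guards on $\xi_i$.

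**Lemma 6.2.** *Given $\Gamma$, we can build in linear time a digraph $G$ with $|V(\Gamma)|+O(\rho+\sum_ih_i)$ vertices whose $s$–$t$ paths are exactly the following:*

- *one path of weight $w(P)$ for each pair of an assignment $\xi$ and an $f$–$g$ path $P$ in $\Gamma_\xi$, and*
- *$\sum_{i=1}^\rho2^{i-1}(2+5h_i)$ further paths, all of weight 0.*

*Proof.* Replace each guarded edge $(u,v)$ by a *switch*. A switch has an input pair $A_0,A_1$, an output pair $A_0',A_1'$, and six private vertices $b,b',\mu,\nu,C_0,C_1$. Its edges are those of the *channel* $u\to b\to b'\to v$ and of the four lanes below.

| State | Forward lane | Return lane |
|---|---|---|
| 0 | $A_0\to b\to\mu\to C_0\to A_0'$ | $A_1'\to\nu\to b'\to C_1\to A_1$ |
| 1 | $A_1\to\mu\to C_1\to A_1'$ | $A_0'\to\nu\to C_0\to A_0$ |

For each variable $\xi_i$, take a chain of $h_i+1$ vertex pairs, with the two vertices of each pair indexed by 0 and 1. Place one switch of $\xi_i$ between every two consecutive pairs. If its guard is $\xi_i=1$, identify its input and output pairs with these pairs, preserving indices. If its guard is $\xi_i=0$, exchange the indices on both pairs.

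Add vertices $f_i,g_i$ for $i\in[1..\rho]$, and set $f_{\rho+1}=f$ and $g_{\rho+1}=g$. Both vertices of the first pair of chain $i$ get an edge from $f_i$ and an edge to $g_i$. Both vertices of its last pair get an edge to $f_{i+1}$ and an edge from $g_{i+1}$. All new edges have weight 0. Finally, set $s=f_1$ and $t=g_1$.

**Claim 6.3.** *Let $\tau\in\{0,1\}$. Consider a graph containing a switch whose input and private vertices have no edges other than those of the switch. Apart from exactly $3-\tau$ paths inside the switch, every $A_\tau$–$A_{1-\tau}$ path consists of the forward lane of state $\tau$, an $A_\tau'$–$A_{1-\tau}'$ path, and the return lane of state $\tau$.*

*Proof.* Let $\tau=0$. The path must begin with $A_0,b$ and end with $C_1,A_1$. The predecessor of $C_1$ is $\mu$ or $b'$.

- If it is $\mu$, then the predecessor of $\mu$ is $b$, since $A_1$ comes last. The path is $A_0\,b\,\mu\,C_1A_1$.
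- If it is $b'$, and $b'$ is preceded by $b$, the path is $A_0\,b\,b'\,C_1A_1$.
- Otherwise, the path ends with $\nu,b',C_1,A_1$. Then $b$ must be followed by $\mu$, then $C_0$, then $A_0'$, because each alternative is used elsewhere on the path. If $\nu$ is preceded by $A_0'$, we get the third path inside the switch. If it is preceded by $A_1'$, the path has the stated form.

Let $\tau=1$. The path must begin with $A_1,\mu$ and end with $C_0,A_0$. The predecessor of $C_0$ is $\mu$ or $\nu$.

- If it is $\mu$, the path is $A_1\,\mu\,C_0A_0$.
- If it is $\nu$, then $\mu$ must be followed by $C_1$ and then $A_1'$. If $\nu$ is preceded by $A_1'$, we get the second path inside the switch. If it is preceded by $A_0'$, the path has the stated form. ◁

The lanes of state 0 use all six private vertices, so deleting them removes the guarded edge. The lanes of state 1 use all private vertices except $b$ and $b'$. After deleting the input pair and the used private vertices, only the channel edges remain at $b$ and $b'$, and they form a subdivision of $(u,v)$. In both states, the output pair loses all its edges into this switch.

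We now classify the $s$–$t$ paths by peeling vertices from both ends and deleting them. By induction on $i$, each assignment to $\xi_1,\dots,\xi_{i-1}$ leaves one subproblem. It asks for an $f_i$–$g_i$ path in the graph where the earlier chains are gone and their guards have been evaluated.

The second and the second-to-last vertex of such a path lie in the first pair of chain $i$. If they coincide, we get one of two paths with two edges. Otherwise, let $\xi_i$ be the index of the second vertex. Delete $f_i$ and $g_i$, and apply Claim 6.3 to the switches of the chain in order. A switch is in state 1 exactly when its guard is true. Over the two values of $\xi_i$, each switch contributes $3+2$ paths that turn around inside it.

A path that passes all these switches continues to $f_{i+1}$ and returns from $g_{i+1}$. This completes the induction, and chain $i$ has contributed $2^{i-1}(2+5h_i)$ paths of weight 0. For $i=\rho+1$, the subproblem of $\xi$ asks for an $f$–$g$ path in a subdivision of $\Gamma_\xi$. ∎

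Next, we let each round search for a triangle.

**Theorem 6.4.** *Fix $r\ge0$. Let $H$ be an undirected graph on $[1..N]$, and let $U_1,\dots,U_r$ be vertex sets of size $D=2^\ell$. In time $\tilde O(N^2+D^r)$, we can compute a digraph with $\tilde O(ND)$ vertices and weights in $\{0,1,2\}$, together with an integer $k=\tilde O(ND^{r+1})$, such that the following holds. The $k$-th shortest simple path has weight 1 if $H$ has an $(r+3)$-clique $\{u_1,\dots,u_r,x,y,z\}$ with $u_i\in U_i$ for all $i$. Otherwise it has weight 2.*

*Proof.* We build a guarded graph with $\rho=r\ell$ variables, which encode a tuple $(u_1,\dots,u_r)\in U_1\times\dots\times U_r$.

A *test* for a condition on one or two of the $u_i$ has an entry and an exit. They are joined by internally disjoint paths, one for each satisfying value. Each path has one unguarded edge followed by edges whose guards spell out that value. Under any assignment, a series of tests has exactly one entry–exit path if all its conditions hold, and none otherwise. The empty series is a single vertex.

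The graph $\Gamma$ has three parts. All weights are 0 unless stated otherwise.

1. *The core.* For each $x\in[1..N]$, take vertices $s_x,t_x$ and three copies $\Psi_x^1,\Psi_x^2,\Psi_x^3$ of the series of tests "$u_i$ is adjacent to $x$", for $i\in[1..r]$. Join $s_x$ to the entry of $\Psi_x^1$. For every ordered pair $(x,y)$ of adjacent vertices, join the exit of $\Psi_x^1$ to the entry of $\Psi_y^2$, the exit of $\Psi_x^2$ to the entry of $\Psi_y^3$, and the exit of $\Psi_x^3$ to $t_y$.

2. *The ladder.* Take vertices $\lambda_0,\dots,\lambda_N$ and $\kappa_0,\dots,\kappa_N$. For each $x\in[1..N]$, add the edges
$$\lambda_{x-1}\to\lambda_x,\quad\lambda_{x-1}\to\kappa_x,\quad\lambda_x\to\kappa_{x-1},\quad\kappa_x\to\kappa_{x-1},\quad t_x\to\lambda_x,$$
and an edge $\kappa_x\to s_x$ of weight 1. The sink is $g=\kappa_0$.

3. *The entrance.* Take the series of tests "$u_i$ is adjacent to $u_j$", for $i<j$. Its entry is the source $f$, and its exit is $\lambda_0$.

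Within the core of $\Gamma_\xi$, the vertex $s_x$ reaches $t_x$ exactly when $x$ lies in a triangle whose vertices are adjacent to all the $u_i$.

**Claim 6.5.** *The graph $\Gamma_\xi$ has exactly $2N$ paths of weight 0 from $\lambda_0$ to $\kappa_0$. It has such a path of weight 1 if and only if some $s_x$ reaches $t_x$ within the core.*

*Proof.* Consider a $\lambda_{x-1}$–$\kappa_{x-1}$ path that avoids the ladder vertices of smaller index. For $x=N+1$ there is none. For $x\le N$, its second and second-to-last vertices lie in $\{\lambda_x,\kappa_x\}$.

- If they coincide, we get one of two paths of weight 0.
- If they are $\lambda_x$ and $\kappa_x$, in this order, we remove both ends and continue with $x+1$.
- If they are $\kappa_x$ and $\lambda_x$, in this order, then $\kappa_x$ is followed by $s_x$ and $\lambda_x$ is preceded by $t_x$.

The first case gives $2N$ paths in total. In the last case the weight is at least 1. Every edge entering the core has weight 1, so the weight is exactly 1 if and only if the part from $s_x$ to $t_x$ stays in the core. Conversely, every $s_x$–$t_x$ path in the core extends to a path of this kind. ◁

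The graph $\Gamma$ has $\tilde O(ND+D^2)=\tilde O(ND)$ vertices and guards, and $\tilde O(N^2)$ edges. Apply Lemma 6.2 and add an edge $(s,t)$ of weight 2.

Let $\chi\le D^r$ be the number of pairwise adjacent tuples $(u_1,\dots,u_r)$, which we count directly. By Lemma 6.2 and Claim 6.5, the number of $s$–$t$ paths of weight 0 is

$$k_0=2N\chi+\sum_{i=1}^\rho2^{i-1}(2+5h_i)=\tilde O(ND^{r+1}).$$

A path of weight 1 exists if and only if the desired clique exists, and a path of weight 2 always exists. So we take $k=k_0+1$. ∎

It remains to choose the parameters.

**Main Theorem 3 (restated).** *Suppose that a combinatorial algorithm approximates the weight of the $k$-th shortest simple path within a factor smaller than 2, for weights in $\{0,1,2\}$, in time $\tilde O(n^c+kn^{2-\varepsilon})$. Then Conjecture 1.1 fails for some $q$. One can take $q=3$ if $c<3$, and $q=7$ if $c=3$.*

*Proof.* We may assume $\varepsilon\le1$. The algorithm distinguishes the two outcomes of Theorem 6.4.

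If $c<3$, take $r=0$ and $D=1$. This detects a triangle in time $\tilde O(N^2+N^c+N^{3-\varepsilon})$.

Now let $c\ge3$. Put $\delta=\varepsilon/4$, and choose an integer $r$ with $\delta(r-c)>c-3$. For $c=3$, we can take $r=4$. Let $D=\Theta(N^\delta)$ be a power of two. Pad $H$ with isolated vertices and partition its vertex set into groups of size $D$.

Apply Theorem 6.4 to each of the $O((N/D)^r)$ sequences of $r$ groups, with repetitions allowed. This detects an $(r+3)$-clique. Building the instances takes $\tilde O(N^{r+2})$ time in total. Solving them takes time

$$\tilde O\Big((N/D)^r\big((ND)^c+ND^{r+1}(ND)^{2-\varepsilon}\big)\Big)\le\tilde O\big(N^{r+c-\delta(r-c)}+N^{r+3-\varepsilon+3\delta}\big).$$

Both exponents are smaller than $r+3$, and the reduction is combinatorial. Hence Conjecture 1.1 fails for $q=r+3$. ∎
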